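\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{Question}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{teo}[lem]{Theorem}
\newtheorem{pro}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cd}{cd}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}

\title{Free factors, hierarchies and profinite completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Does a free decomposition of the profinite completion of a group come from the group itself? We show that it does for groups with an efficient hierarchy, which include all virtually compact special groups. For such a group $G$, a closed finitely generated subgroup is a free factor exactly when its closure is a free profinite factor of $\widehat G$, and $G$ is a non-trivial free product exactly when $\widehat G$ is. Free groups are profinitely rigid in this class. This extends theorems of Garrido and Jaikin-Zapirain and of Jaikin-Zapirain, Souza and Zalesski. The proof combines the flatness of completed group algebras of free groups with Whitehead's method.
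\end{abstract}

\maketitle

\section{Introduction}

The finite quotients of a finitely generated residually finite group $G$ are assembled in its profinite completion $\widehat G$, and one would like to know which features of $G$ can be read from $\widehat G$. Free products are a basic test case. If $G=H*L$, then $\widehat G$ is the free profinite product $\overline H\amalg\overline L$ of the closures. The converse is closely tied to Remeslennikov's problem \cite[Problem 5.48]{Kou}, which asks whether $G$ is free when $\widehat G$ is a free profinite group. Garrido and Jaikin-Zapirain \cite{GJ} posed it in two forms.

\begin{Question}\label{q:main}
Let $G$ be finitely generated and residually finite.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If the closure of $H\le G$ is a free profinite factor of $\widehat G$, is $H$ a free factor of $G$?
\item If $\widehat G$ is a non-trivial free profinite product, is $G$ a non-trivial free product?
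\end{enumerate}
\end{Question}

For finitely generated $H$, part (i) was answered positively for free groups by Puder and Parzanchevski \cite{PP} and by Wilton \cite{Wi18}, and for virtually free groups in \cite{GJ}; see also \cite{Wy}. Part (ii) holds for virtually free groups \cite{BPZ} and for fundamental groups of closed orientable $3$-manifolds \cite{WZ}. The closest earlier work is that of Jaikin-Zapirain, Souza and Zalesski \cite{JSZ}, on LERF graphs of virtually free groups with virtually cyclic edge groups. They prove (ii) for these groups, and they prove (i) when $H$ has at most one end or is conjugate into a vertex group. One of their ingredients is the existence of surface subgroups \cite{Wi18}.

We do not use surface subgroups. This allows us to treat arbitrary finitely generated edge groups, and to iterate. A cocompact action of a residually finite group $G$ on a tree is \textbf{efficient} if every vertex and edge stabiliser is finitely generated, is closed in the profinite topology of $G$, and inherits its own full profinite topology. Let $\HH$ be the smallest class of groups that contains the trivial group and contains $G$ whenever
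\begin{itemize}
\item a subgroup of finite index in $G$ lies in $\HH$, or
\item $G$ acts efficiently on a tree with vertex stabilisers in $\HH$.
\end{itemize}
This class contains the groups of \cite{JSZ} just mentioned and all virtually compact special groups (Proposition \ref{pro:examples}). By \cite{Ag,Wise21}, it therefore contains limit groups, one-relator groups with torsion and all cubulated hyperbolic groups.

For $H\le G$ and a homomorphism $\gamma$ from $H$ to a finite group $P$, let $h(G,H,\gamma,P)$ be the number of extensions of $\gamma$ to $G$.

\begin{teo}\label{teo:main}
Let $G\in\HH$, and let $H$ be a finitely generated subgroup that is closed in the profinite topology of $G$. The following are equivalent:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $H$ is a free factor of $G$;
\item for each finite group $P$, the number $h(G,H,\gamma,P)$ does not depend on $\gamma\in\Hom(H,P)$;
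\item $\overline H$ is a free profinite factor of $\widehat G$.
\end{enumerate}
Moreover, $G$ is a non-trivial free product if and only if $\widehat G$ is a non-trivial free profinite product.
\end{teo}

The hypothesis that $H$ is closed holds automatically if $G$ is LERF, and it cannot be omitted in general. For a suitable free group $F$ there is a proper finitely generated subgroup $H<F\times F$ whose inclusion induces an isomorphism of profinite completions \cite{PT}. In $(F\times F)*\Z$ this subgroup satisfies (b) and (c), but not (a).

Theorem \ref{teo:main} follows from a statement about trees.

\begin{teo}\label{teo:tree}
Let $G\in\HH$ and let $\widehat G$ act on a profinite tree $S$ with trivial edge stabilisers. Then $G$ acts on a simplicial tree $T$ with trivial edge stabilisers in such a way that a subgroup of $G$ fixes a vertex of $T$ if and only if it fixes a vertex of $S$.
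\end{teo}

\begin{cor}\label{cor:grushko}
Let $G=G_1*\dots*G_s*F_r$ and $B=B_1*\dots*B_t*F_q$ be Grushko decompositions of groups in $\HH$. If $\widehat G\cong\widehat B$, then $r=q$, $s=t$ and, after reordering, $\widehat{G_i}\cong\widehat{B_i}$ for all $i$. In particular, a group in $\HH$ with the profinite completion of a free group is free.
\end{cor}

The last assertion was proved for limit groups and hyperbolic graphs of free groups with cyclic edge groups in \cite{Wi18}, and without hyperbolicity in \cite{Mo}. Our method also gives a version for a single prime.

\begin{teo}\label{teo:cd}
Suppose that $G\in\HH$ is not virtually free, and let $p$ be any prime. Then every open subgroup $U$ of $\widehat G$ has $\cd_p U\ge2$. In particular, $H^2(G_0,\F_p)\ne0$ for some subgroup $G_0$ of finite index in $G$.
\end{teo}

Let us describe the proof. Section \ref{sec:whitehead} reduces a graph of groups to a form in which every edge of every free splitting of a vertex group is crossed by at least two edge groups. It then shows that this condition survives when deep finite-index subgroups of the free factors are killed. The reduction follows Diao and Feighn \cite{DF} (compare \cite{To,MS}), and the local analysis adapts Whitehead's cut vertex argument \cite{Wh} (compare \cite{BM,Wi24}). Killing deep subgroups is modelled on Dehn filling as used in \cite{AGM,Wise21}.

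Section \ref{sec:free} treats graphs of free groups. In the malnormal case we show that $H^1(G,\F_p[[\widehat G]])$ vanishes for groups in the reduced form. The main new point is that the first cohomology modules of the edge groups can be replaced by finite quotients, after which the flatness theorem of \cite{GJ} applies. Section \ref{sec:proof} combines these results in a combination theorem (Theorem \ref{teo:comb}), from which the statements above follow.

We do not settle Question \ref{q:main} for closed subgroups of arbitrary groups. Since we use efficiency, we also do not answer the question in \cite{JSZ} of whether residual finiteness can replace the LERF hypothesis there. The natural general problem is the following.

\begin{Question}
Does Theorem \ref{teo:tree} hold for every finitely generated residually finite group?
\end{Question}

A positive answer would solve Remeslennikov's problem, because a free profinite group acts freely on a profinite tree.

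\section{Preliminaries}\label{sec:prelim}

Actions on simplicial trees are cocompact and without inversions, and $G_x$ is the stabiliser of $x$. An element or subgroup is \textbf{elliptic} if it fixes a vertex. A statement holds \textbf{for deep $N$} if it holds for all normal subgroups $N$ of finite index inside some fixed subgroup of finite index. ``Closed'' refers to the profinite topology.

\subsection{Free splittings}
A \textbf{free splitting} of a finitely generated group $A$ is a tree $T$, possibly a point, with a minimal action of $A$ that has trivial edge stabilisers. Its vertex stabilisers are free factors of $A$. A non-trivial element fixes at most one vertex, and a subgroup consisting of elliptic elements is elliptic. If $C\le A$ is finitely generated and not elliptic, then $T_C$ denotes its minimal subtree. This is the union of the axes of elements of $C$, and it has no leaves. If $C$ is elliptic, then $T_C$ denotes a vertex fixed by $C$.

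Let $\E(T)$ be the set of elliptic elements. Let $s(T)$ be the number of orbits of vertices with non-trivial stabiliser, and $r(T)$ the first Betti number of $T/A$. The number $\mu(T)=s(T)+2r(T)$ depends only on $\E=\E(T)$, so we also write it as $\mu(A,\E)$. If $Y$ is a free splitting with $\E\subseteq\E(Y)$, then replacing each vertex $y$ of $Y$ by $T_{A_y}$ gives
\begin{equation}\label{eq:mu}
\mu(A,\E)=2r(Y)+\sum_{y\in V(Y)/A}\mu(A_y,\E\cap A_y).
\end{equation}
A non-trivial group has $\mu\ge1$, with equality only if it is elliptic. Hence
\begin{equation}\label{eq:drop}
\E(T)\subsetneq\E(Y)\quad\Longrightarrow\quad\mu(Y)<\mu(T).
\end{equation}

\begin{lem}\label{lem:fill}
Let $T$ be a free splitting of a residually finite group $A$, and let $C\le A$ be finitely generated and closed. Put $K=\langle N\cap\E(T)\rangle$ and $K_C=\langle N\cap\E(T)\cap C\rangle$. The following hold for deep $N$.
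\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item $T/K$ is a free splitting of $A/K$ with finite vertex stabilisers, and $\mu(T/K)=\mu(T)$.
\item $K\cap C=K_C$, and $(N\cap C)/K_C$ is a free factor of the free group $N/K$.
\item If $C$ is not elliptic, then $T_C/K_C$ embeds in $T/K$ as the minimal subtree of $C/K_C$.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient $T/K$ is a tree because $K$ is generated by elliptic elements. For deep $N$, non-trivial vertex stabilisers of $A$ and of $C$ have non-trivial images. So $T/K$ and $T_C/K_C$ have no leaves and are minimal. This gives (1).

For (2) and (3) we may assume that $C$ is not elliptic. Let $e_1,\dots,e_n$ represent the $C$-orbits of edges of $T_C$. For $i\ne j$ there is at most one $a\in A$ with $ae_i=e_j$. It lies outside $C$, and hence outside $NC$ for deep $N$. It follows that $T_C/(N\cap C)\to T/N$ is injective on edges. Such a map is an identification of vertices followed by the inclusion of a subgraph. It therefore embeds the fundamental group $(N\cap C)/K_C$ as a free factor of $\pi_1(T/N)=N/K$, which proves (2). Now $T_C/K_C\to T/K$ is a map of trees that is injective on edges, so it is an embedding.
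\end{proof}

\subsection{Efficient actions}
Let $G$ act efficiently on $X$. For $N\unlhd G$ of finite index, let $G(N)$ and $X(N)$ be the quotients of $G$ and $X$ by the subgroup generated by all $N\cap G_v$. Then $G(N)$ acts on the tree $X(N)$ with finite stabilisers, so it is virtually free and hence LERF. Since edge groups are closed, each finite subtree of $X$ embeds in $X(N)$ for deep $N$.

Subgroups of finite index in $G$ act efficiently on $X$. If $\Delta$ is a connected subgraph of $X/G$, then the corresponding subgroup $G_\Delta$ is closed and inherits its full profinite topology. Indeed, for deep $N$, a given finite quotient of $G_\Delta$ factors through its image in $G(N)$, and a given element outside $G_\Delta$ maps outside this image. Thus deleting or collapsing orbits of edges produces efficient actions.

An action is \textbf{clean} if the vertex groups are finitely generated free groups and each edge group is a free factor of both adjacent vertex groups. The next lemma is standard; compare \cite[Theorem 3.4]{Wise02}.

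\begin{lem}\label{lem:clean}
If $G$ acts on a tree and the action of a normal subgroup $G_0$ of finite index is clean, then the action of $G$ is efficient.
\end{lem}

\begin{proof}
For each vertex or edge $x$, let $F_x(n)$ be the intersection of the normal subgroups of index at most $n$ in $G_0\cap G_x$. As free factors are retracts, $F_v(n)\cap G_e=F_e(n)$ when $e$ is incident to $v$. So $G$ maps onto the fundamental group of the graph of finite groups $G_x/F_x(n)$. Edge groups are closed in vertex groups, so each finite subtree embeds in the tree of this quotient for large $n$. These quotients are LERF, and the $F_x(n)$ are cofinal in $G_x$. The lemma follows.
\end{proof}

\begin{pro}\label{pro:examples}
The class $\HH$ contains all virtually compact special groups, all groups with a clean action, and all LERF fundamental groups of finite graphs of finitely generated virtually free groups with finitely generated edge groups.
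\end{pro}

\begin{proof}
Finitely generated virtually free groups lie in $\HH$. In a LERF group every finitely generated subgroup is closed and inherits its full profinite topology. Together with Lemma \ref{lem:clean}, this gives the last two classes.

Cut a compact special cube complex with two-sided hyperplanes along a hyperplane. The pieces are special complexes with fewer edges. The pieces and the hyperplane map to the original complex by local isometries, so their fundamental groups are virtual retracts \cite[Section 6]{HW}. The splitting is therefore efficient, and we conclude by induction on the number of edges.
\end{proof}

\subsection{Profinite trees}
A \textbf{profinite tree} $S$ is a profinite graph, with closed vertex and edge sets $V$ and $E$, such that
\begin{equation}\label{eq:tree}
0\to\F_p[[E]]\to\F_p[[V]]\to\F_p\to0
\end{equation}
is exact for every prime $p$. We use the following facts from \cite[Sections 4.1 and 6.3]{Ri}.
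\begin{itemize}
\item A finite group acting on $S$ fixes a vertex.
\item An element that fixes two vertices fixes an edge.
\item The quotient of $S$ by a closed normal subgroup that is topologically generated by elliptic elements is a profinite tree.
\item A group $\Gamma_1\amalg\dots\amalg\Gamma_s\amalg\widehat{F_r}$ acts on a profinite tree with trivial edge stabilisers, and the non-trivial vertex stabilisers are the conjugates of the non-trivial $\Gamma_i$. This is its \textbf{standard tree}.
\end{itemize}
By compactness, a profinite group $\Gamma$ fixes a vertex of $S$ if it fixes a vertex of $S/U$ for all open normal subgroups $U$.

A \textbf{$\Gamma$-tree} is a profinite tree on which $\Gamma$ acts continuously with trivial edge stabilisers. A non-trivial subgroup fixes at most one of its vertices. If $S$ is a $\widehat G$-tree and $K\unlhd G$ is generated by $S$-elliptic elements, then $S/\overline K$ is a $\widehat{G/K}$-tree.

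A free splitting $T$ of $G$ \textbf{resolves} $S$ if the same subgroups of $G$ are elliptic in $T$ and in $S$. We then say that $S$ is \textbf{resolved for $G$}.

\begin{lem}\label{lem:collapse}
Let $S$ be a $\widehat G$-tree. If $G$ acts on a tree with $S$-elliptic vertex stabilisers, then $G$ has a free splitting with $S$-elliptic vertex stabilisers in which the original vertex stabilisers are elliptic.
\end{lem}

\begin{proof}
Collapse all edges with non-trivial stabiliser and pass to a minimal subtree. Along a collapsed subtree, the vertex stabilisers all have the same unique fixed vertex in $S$. The stabiliser of the subtree permutes them, so it fixes that vertex too.
\end{proof}

For a finitely generated profinite group $\Gamma$ put
\[L_p(\Gamma)=\varprojlim_U H^1(U,\F_p),\]
where $U$ runs over the open subgroups and the maps are corestrictions. If $G$ is finitely generated, Shapiro's lemma gives $L_p(\widehat G)=H^1(G,\F_p[[\widehat G]])$.

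\begin{lem}\label{lem:L}
Let $\Gamma$ be a finitely generated profinite group.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item If $L_p(\Gamma)=0$ for all $p$, then $\Gamma$ fixes a vertex in every $\Gamma$-tree.
\item If $L_p(\Gamma)=0$ and $p$ divides $|\Gamma|$, then $\cd_p\Gamma\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The dual of \eqref{eq:tree} is a sequence $0\to\F_p\to C(V)\to C(E)\to0$ of spaces of continuous functions. Let $W_U$ be the image of the connecting map $C(E)^U\to H^1(U,\F_p)$. Since $\Gamma$ acts freely on $E$, the corestrictions between the groups $C(E)^U$ are onto. So the $W_U$ form a surjective inverse system with limit inside $L_p(\Gamma)$, and they all vanish. Thus $C(V/U)\to C(E/U)$ is onto for all $p$, which says that the connected graph $S/U$ is a profinite tree. For normal $U$, the finite group $\Gamma/U$ fixes a vertex of it. Hence $\Gamma$ fixes a vertex of $S$.

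(2) If $\cd_p\Gamma\le1$, then the corestrictions on $H^1$ are onto \cite[I.3.3]{Se}. So $H^1(U,\F_p)=0$ for all open $U$, and $p$ does not divide $|\Gamma|$.
\end{proof}

\subsection{Group algebras}
We need three known results.

\begin{teo}\label{teo:known}
Let $k=\F_p$ and let $G$ be a finitely generated virtually free group.
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item If $G$ is free, then every finitely presented $k[G]$-module is residually finite.
\item If $\widehat G$ acts freely on a profinite space $E$, then $k[[E]]$ is a direct union of free $k[G]$-modules. In particular it is flat.
\item If $d$ is a derivation from $G$ to a projective $k[G]$-module, then $G$ acts on a tree with finite edge stabilisers and with $\ker d$ as a vertex stabiliser.
\end{enumerate}
\end{teo}

Part (1) is deduced from \cite{RR} in the proof of \cite[Proposition 5.3]{GJ}. Part (3) is due to Dicks and Dunwoody \cite[Theorem III.4.6]{Di}. Part (2) is \cite[Corollary 5.6]{GJ} for $E=\widehat G$; see also \cite{JSZ}. In general, $E\to E/\widehat G$ has a continuous section, so $k[[E]]\cong k[G]\otimes_{k[F]}k[[\widehat F]]^I$ for a free subgroup $F$ of finite index and some set $I$. Products of flat modules over the coherent ring $k[F]$ are flat \cite{Ch}, and flat $k[F]$-modules are direct unions of free ones \cite[Proposition 5.4]{GJ}.

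\section{Patterns in free products}\label{sec:whitehead}

This section introduces a strong form of relative free indecomposability. We show that it passes to the quotients of Lemma \ref{lem:fill}, and that it can be arranged at the vertices of a graph of groups.

\begin{definition}
A \textbf{pattern} $(A,\E,\Omega)$ consists of a finitely generated group $A$, the set $\E$ of elliptic elements of some free splitting of $A$, and an $A$-set $\Omega$ with finitely many orbits and finitely generated stabilisers. The elements of $\Omega$ are called \textbf{colours}.

In a free splitting $T$, write $T_\alpha=T_{A_\alpha}$ for $\alpha\in\Omega$. The \textbf{weight} $w(e)$ of an edge is the number of colours $\alpha$ with $e\subseteq T_\alpha$. For $m\in\{1,2\}$, the pattern is \textbf{$m$-thick} if every edge of every free splitting $T$ with $\E\subseteq\E(T)$ has weight at least $m$.
\end{definition}

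Weights are finite, because $T_\alpha/A_\alpha$ is finite and edge stabilisers are trivial. A \textbf{direction} at a vertex $v$ is an edge at $v$, oriented away from $v$. A colour $\alpha$ \textbf{contains} a direction if $T_\alpha$ does, and it \textbf{meets} a set of directions if it contains one of them. A colour that contains one direction at $v$ contains at least two.

Fix $m$. A \textbf{defect} at $v$ is a pair $(Z,D)$ of disjoint sets of directions at $v$, with $Z\ne\emptyset$ and $|D|\le1$, such that:
\begin{itemize}
\item the directions in $Z\cup D$ lie in distinct $A$-orbits, and some direction at $v$ is not in $Z\cup D$;
\item at most $m-1$ colours both meet $Z$ and contain a direction at $v$ outside $Z\cup D$, and any such colour contains $D$.
\end{itemize}

\begin{lem}\label{lem:nodefect}
If $(A,\E,\Omega)$ is $m$-thick, then there is a free splitting $T$ with $\E(T)=\E$ that has no defect. If $\E\ne\{1\}$, we may also require all its vertex stabilisers to be non-trivial.
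\end{lem}

\begin{proof}
Among the free splittings with $\E(T)=\E$, choose $T$ to minimise the total weight $\sum_{e\in E(T)/A}w(e)$.

Call an edge \emph{collapsible} if it joins a vertex with trivial stabiliser to a vertex in another orbit. Collapsing its orbit changes neither $\E(T)$ nor the other weights. As weights are positive, $T$ has no collapsible edge. This proves the last assertion.

Let $W$ be a non-empty proper set of directions at $v$ lying in distinct orbits. Form $T^W$ by moving $W$ to a new vertex, joining this vertex to $v$ by a new edge, and doing the same at all translates. The new vertices have trivial stabilisers, $\E(T^W)=\E$, and the old weights are unchanged. The weight $w(W)$ of the new edge is the number of colours containing both a direction in $W$ and a direction at $v$ outside $W$. By thickness,
\begin{equation}\label{eq:w1}
w(W)\ge m.
\end{equation}
Suppose that $z\in W$ and that the reverse of $z$ is not in the orbit of an element of $W$. Then $z$ is collapsible in $T^W$, and the choice of $T$ gives
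\begin{equation}\label{eq:w2}
w(W)\ge w(z).
\end{equation}

Now let $(Z,D)$ be a defect. If $D=\emptyset$, then $w(Z)<m$, contrary to \eqref{eq:w1}. So $D=\{d\}$. Put $W=Z\cup D$, and let $n$ be the number of colours that contain $d$ and have all their directions at $v$ in $W$. The definition of a defect gives $w(Z)\le n+m-1$ and $w(W)=w(d)-n$. Therefore
\[w(Z)+w(W)<w(d)+m.\]
If the reverse of $d$ is not in the orbit of an element of $Z$, then $w(W)\ge w(d)$ by \eqref{eq:w2}. If it is in the orbit of $z\in Z$, then $w(Z)\ge w(z)=w(d)$ by \eqref{eq:w2}. In both cases \eqref{eq:w1}, applied to the other set, gives a contradiction.
\end{proof}

\begin{pro}\label{pro:persist}
Let $(A,\E,\Omega)$ be an $m$-thick pattern, with $A$ residually finite and all $A_\alpha$ closed. Put $K=\langle N\cap\E\rangle$. For deep $N$, every edge of every free splitting of $A/K$ has weight at least $m$ with respect to the colours $\Omega/K$.
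\end{pro}

\begin{proof}
We may assume that $\E\ne\{1\}$. Take $T$ from Lemma \ref{lem:nodefect}, and denote images modulo $K$ by primes. For deep $N$, the vertex stabilisers of $T'$ are finite and non-trivial, and Lemma \ref{lem:fill} applies to every $A_\alpha$. Colours with $A_\alpha$ elliptic contribute to no weight, so we ignore them.

\medskip
\noindent\textbf{Step 1: $T'$ has no defect.}
Let $n$ be the number of orbits of directions in $T$. Call two directions at $v$ \emph{neighbours} if both are contained in a colour $\alpha$ with $A_\alpha\cap A_v=1$. This defines a locally finite graph on the directions, with finitely many orbits of vertices. Hence, for deep $N$:
\begin{enumerate}[label=(\roman*)]
\item if $v\in T_\alpha$ and $A_\alpha\cap A_v\ne1$, then $A_\alpha\cap A_v$ has non-trivial image in $A'$;
\item every ball of radius $n$ in this graph injects into the set of directions of $T'$;
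\item the colours that meet such a ball inject into $\Omega'$.
\end{enumerate}
Here (iii) uses that the $A_\alpha$ are closed.

Suppose that $(Z',D')$ is a defect at $v'$. Call a colour \emph{confined} if it meets $Z'$ and all its directions at $v'$ lie in $Z'\cup D'$. These directions lie in distinct orbits. So by (i), every lift $\alpha$ of a confined colour through $v$ has $A_\alpha\cap A_v=1$. By Lemma \ref{lem:fill}(3), the directions of $\alpha$ at $v$ map onto those of $\alpha'$ at $v'$.

Replace $Z'$ by one class of the equivalence relation on $Z'$ generated by lying in a common confined colour. Then replace $D'$ by $\emptyset$ if no confined colour contains it. We still have a defect, and now $Z'\cup D'$ is connected through confined colours. It has at most $n$ elements, so it lifts to a set $Z\cup D$ of directions at $v$ inside a ball of radius $n-1$.

Let $\alpha$ be a colour meeting $Z$. If $\alpha'$ is confined, then the directions of $\alpha$ at $v$ lie in the concentric ball of radius $n$, so they lie in $Z\cup D$ by (ii). Otherwise $\alpha'$ is one of at most $m-1$ colours, and it contains $D'$. By (iii), $\alpha$ is determined by $\alpha'$ and contains $D$. So $(Z,D)$ is a defect of $T$, a contradiction.

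\medskip
\noindent\textbf{Step 2: an edge of small weight gives a defect.}
Let $Y$ be a free splitting of $A'$ with an edge $\varepsilon$ of weight less than $m$. Call a colour $\beta\in\Omega'$ \emph{exceptional} if $\varepsilon\subseteq Y_\beta$. There are at most $m-1\le1$ of these.

The stabiliser of each vertex $u$ of $T'$ fixes a unique vertex $f(u)$ of $Y$. Let $\varphi(u)\in\{0,1\}$ record the side of $\varepsilon$ on which $f(u)$ lies. The function $\varphi$ is not constant, since $Y$ is minimal. It changes value along only finitely many edges, since $A'$ acts freely on the edges of $Y$.

If $\beta$ is not exceptional, then $\varphi$ takes a single value on all but finitely many vertices of $T'_\beta$. Indeed, let $u\in T'_\beta$ and $c\in A'_\beta$. Then $\varepsilon$ separates $f(cu)$ from $Y_\beta$ only if $c^{-1}\varepsilon$ lies on the geodesic from $f(u)$ to $Y_\beta$, which happens for finitely many $c$.

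Choose a root $o$ in $T'$, lying in the subtree of the exceptional colour if there is one. Take an edge farthest from $o$ along which $\varphi$ changes, and let $v$ be its endpoint nearer to $o$. If $v\ne o$, let $d$ be the direction at $v$ towards $o$. Call the other directions at $v$ \emph{outgoing}. On the branch beyond each outgoing direction, $\varphi$ is constant. Let $Z\ne\emptyset$ be the set of outgoing directions for which this constant differs from $\varphi(v)$.

Let $z\in Z$ and $1\ne a\in A'_v$. Seen from $f(v)$, the branch beyond $az$ is mapped beyond $a\varepsilon$. The geodesics from $f(v)$ to $\varepsilon$ and to $a\varepsilon$ start with different edges, because $a$ fixes no edge. Hence
\begin{equation}\label{eq:branch}
\varphi=\varphi(v)\text{ on the branch beyond }az.
\end{equation}
In particular, the directions in $Z$ lie in distinct orbits.

Let $\beta$ be a non-exceptional colour meeting $Z$. Each of its directions at $v$ leads to infinitely many vertices of $T'_\beta$. So all its outgoing directions lie in $Z$. If $d$ is in the orbit of an element of $Z$, then $\beta$ does not contain $d$, by \eqref{eq:branch}. In this case, and also when $v=o$, the pair $(Z,\emptyset)$ is a defect. In the remaining case $(Z,\{d\})$ is a defect, since an exceptional colour through $v$ contains $d$. This contradicts Step 1.
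\end{proof}

Now let $G$ act efficiently on $X$. Let $\E\subseteq G$ be a conjugation-invariant set such that each $\E\cap G_v$ is the set of elliptic elements of a free splitting of $G_v$. The \textbf{pattern at $v$} is $(G_v,\E\cap G_v,\Omega_v)$, where $\Omega_v$ is the set of edges at $v$. Put
\[c(X)=\sum_{v\in V(X)/G}\max\{2\mu(G_v,\E\cap G_v)-1,\,0\}.\]
We call $X$ \textbf{malnormal} if distinct edges with a common vertex have trivially intersecting stabilisers. The next lemma is a form of the simplification moves of \cite{DF}.

\begin{lem}\label{lem:move}
If the pattern at some vertex of $X$ is not $2$-thick, then $G$ acts efficiently on a tree $X_1$ with $c(X_1)<c(X)$, whose vertex groups are free factors of those of $X$. If $X$ is malnormal, so is $X_1$.
\end{lem}

\begin{proof}
Some $G_v$ has a free splitting $T^v$ with $\E\cap G_v\subseteq\E(T^v)$ and with an edge of weight at most $1$. After collapsing, we may assume that it has one orbit of edges. Define $T^u$ by translation for $u$ in the orbit of $v$, and let $T^u$ be a point for all other $u$.

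For each edge $e$ with endpoint $u$, choose the subtree $T^u_{G_e}$ equivariantly. At most one orbit of pairs $(u,e)$ gives a subtree that is not a point. As there are no inversions, this happens for at most one endpoint of each edge. For each edge $e$ with endpoints $u_1,u_2$, attach to $\bigsqcup_uT^u$ the join of $T^{u_1}_{G_e}$ and $T^{u_2}_{G_e}$, which is an edge or a cone over a tree. The resulting $2$-complex is contractible. Each edge of each $T^u$ lies in at most one triangle. Collapsing every triangle from that edge leaves a tree $X_1$.

The vertex groups of $X_1$ are those of the $T^u$. Each edge group is trivial or is a vertex group of a free splitting $T^u_{G_e}$ of some $G_e$. A retract of a residually finite group is closed and inherits its full profinite topology, so the action is efficient. Equation \eqref{eq:mu} gives $c(X_1)<c(X)$.

Finally, distinct edges of $X_1$ that come from the same edge $e$ end at distinct vertices of $T^u_{G_e}$, so their stabilisers intersect trivially. Hence malnormality is preserved.
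\end{proof}

\section{Completions of graphs of free groups}\label{sec:free}

The aim of this section is the following result.

\begin{teo}\label{teo:free}
Let $G$ act efficiently on a tree $X$ with free vertex groups. If $G$ is not free, then it has a finitely generated non-free subgroup $H$ such that $L_p(\overline H)=0$ for every prime $p$.
\end{teo}

Such an $H$ cannot act freely on $X$, so it contains a non-trivial element of a vertex group. We begin with the malnormal case.

\begin{pro}\label{pro:malnormal}
Let $G$ act efficiently on a malnormal tree $X$ with at least one edge, with free vertex groups and non-trivial edge groups. Suppose that the pattern at every vertex, with $\E=\{1\}$, is $2$-thick. Then $L_p(\widehat G)=0$ for every $p$.
\end{pro}

\begin{proof}
Put $k=\F_p$ and $\Lambda=k[[\widehat G]]$. For a vertex or edge $x$, let $D_x=H^1(G_x,k[G_x])$. This is a finitely presented right $k[G_x]$-module. Since $G_x$ is free of finite rank, $H^1(G_x,M)=D_x\otimes_{G_x}M$ for every left module $M$.

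For each vertex $v$ take, equivariantly, a free splitting $T$ of $G_v$ given by Lemma \ref{lem:nodefect}. The action on $T$ is free, and $D_v$ is the compactly supported cohomology $H^1_c(T,k)$. Equivalently, $D_v$ is the space of locally constant functions $\partial T\to k$ modulo constants. In the same way $D_e=H^1_c(T_e,k)$ for $e\in\Omega_v$. Restriction in group cohomology is given by the map
\[D_v\longrightarrow\bigoplus_{e\in\Omega_v}D_e\]
that restricts functions to the sets $\partial T_e$.

Let $e\ne f$ in $\Omega_v$. Two distinct edges of $T_e\cap T_f$ cannot lie both in one $G_e$-orbit and in one $G_f$-orbit, because $G_e\cap G_f=1$. So the number of edges in $T_e\cap T_f$ is bounded by a constant $R$, which we take to be independent of $v$, $e$ and $f$.

Up to translation, only finitely many classes in $D_e$ are represented by a cochain supported in a ball of radius $R+1$ in $T_e$. Using Theorem \ref{teo:known}(1), choose a finite quotient module $Q_e$ of $D_e$ in which all non-zero classes of this kind survive, for the trees at both endpoints of $e$. Make these choices equivariantly.

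\medskip
\noindent\textbf{Step 1: for each $e_0\in\Omega_v$, the map $D_v\to\bigoplus_{e\ne e_0}Q_e$ is injective.}
We use an extremal vertex argument, in the spirit of \cite{De}. Suppose that a non-constant function $\varphi$ on $\partial T$ lies in the kernel. Choose a root $o\in T_{e_0}$. Let $u$ be a vertex farthest from $o$ such that $\varphi$ is not constant on the set of ends of rays from $o$ through $u$, and let $r$ be its distance from $o$. Then $\varphi$ is represented by a cochain supported in the ball of radius $r+1$ about $o$. It also defines a non-constant function on the outgoing directions at $u$, that is, those not pointing towards $o$.

If $r>R$, call a colour $e$ \emph{exceptional} when $T_e$ contains the last $R+1$ edges of $[o,u]$. If $r\le R$, call $e$ exceptional when $e=e_0$ and $u\in T_{e_0}$. In either case there is at most one exceptional colour, and for $u\ne o$ it contains the direction $d$ from $u$ towards $o$.

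Let $e$ be a non-exceptional colour with $u\in T_e$. Then $e\ne e_0$, and the vertex of $T_e$ nearest to $o$ lies on $[o,u]$ within distance $R$ of $u$. So the restriction of our cochain to $T_e$ is supported in the ball of radius $R+1$ about that vertex. It vanishes in $Q_e$, and therefore in $D_e$. Thus $\varphi$ is constant on $\partial T_e$, and takes one value on all outgoing directions of $e$ at $u$.

Let $Z$ be a non-empty level set of $\varphi$ on the outgoing directions at $u$. We have shown that $(Z,\{d\})$ is a defect if $u\ne o$, and that $(Z,\emptyset)$ is a defect if $u=o$. This contradicts the choice of $T$.

\medskip
\noindent\textbf{Step 2: reduction to finite modules.}
By Step 1 there is an exact sequence of $k[G_v]$-modules
\begin{equation}\label{eq:Mv}
0\to D_v\to\bigoplus_{e\in\Omega_v}Q_e\to M_v\to0
\end{equation}
in which each $Q_e$ embeds in $M_v$. The module $M_v$ is finitely presented. By Theorem \ref{teo:known}(1), it has a finite quotient $P_v$ in which each $Q_e$ still embeds. Choose the $P_v$ equivariantly. For a left $k[G]$-module $M$, the embeddings at the two ends of each edge define a map
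\[\theta_M\colon\bigoplus_{e\in E(X)/G}Q_e\otimes_{G_e}M\longrightarrow\bigoplus_{v\in V(X)/G}P_v\otimes_{G_v}M.\]

We claim that $\theta_\Lambda$ is injective. For deep $N$, each $N\cap G_v$ acts trivially on $P_v$. Then $\theta_{k[G(N)]}$ is a map from a sum of modules $Q_e$ over the edges of the tree $X(N)$ to a sum of modules $P_v$ over its vertices. A non-zero element of the source is supported on a finite forest, and its image is non-zero at any leaf of that forest. So $\theta_{k[G(N)]}$ is injective. Since $G(N)$ is virtually free, Theorem \ref{teo:known}(2) shows that $\theta_M$ is injective for $M=k[[\widehat{G(N)}]]$. Now $\Lambda$ is the inverse limit of these profinite modules, and tensoring with a finitely presented module commutes with this limit. This proves the claim.

\medskip
\noindent\textbf{Step 3: conclusion.}
Let $x\in H^1(G,\Lambda)$. Let $x_v\in D_v\otimes_{G_v}\Lambda$ be its restriction to $G_v$, and let $q_e\in Q_e\otimes_{G_e}\Lambda$ be the image of its restriction to $G_e$. By efficiency $\widehat{G_v}$ acts freely on $\widehat G$, so $\Lambda$ is flat over $k[G_v]$. Thus \eqref{eq:Mv} remains exact after tensoring with $\Lambda$, and its first map sends $x_v$ to the family of the $q_e$ at $v$.

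It follows that $\theta_\Lambda((q_e)_e)=0$. By Step 2 all $q_e$ vanish, and hence all $x_v$ vanish. Finally, the closure of $G_e$ contains $\widehat\Z$, so $\Lambda^{G_e}=0$ by \cite[Lemma 2.2]{GJ}. The Mayer--Vietoris sequence now gives $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:free}]
The group $G$ is torsion-free and not free, so by Stallings' theorem \cite{St} no subgroup of finite index is free. By Lemma \ref{lem:fill}(2), applied to free actions of the vertex groups, we may pass to a subgroup of finite index and assume that the action is clean.

By a path we mean an oriented geodesic in $X$ with at least one edge. Extending a path by one edge intersects its stabiliser with a free factor of a vertex group containing that stabiliser. Induction and Kurosh's theorem therefore show that:
\begin{itemize}
\item the stabiliser of a path is a finitely generated free factor of the stabiliser of each subpath;
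\item for each $n$, there are finitely many orbits of paths of length $n$ with non-trivial stabiliser.
\end{itemize}

\medskip
\noindent\textbf{Case 1: arbitrarily long paths have non-trivial stabiliser.}
The largest rank of the stabiliser of a path of length $n$ is non-increasing in $n$. So it equals a constant $r\ge1$ for all $n\ge\ell$, say. Take a very long path whose stabiliser $I$ has rank $r$. Every subpath of length $\ell$ has stabiliser exactly $I$, and some $t\in G$ carries one such subpath to a later one. Then $t$ normalises $I$ and is not elliptic. The group $H=I\rtimes\langle t\rangle$ is not free.

For deep $N$, the image of $I$ in $G(N)$ is finite and the image of $t$ has infinite order. Hence $\overline H/\overline I\cong\widehat\Z$. Also, $\overline I=\widehat I$ has order divisible by $p^\infty$.

Let $U$ be open in $\overline H$ and put $J=U\cap\overline I$. Choose an open subgroup $U_1\le U$ such that $J_1=U_1\cap\overline I$ has index divisible by $p$ in $J$. A class in $H^1(U_1,\F_p)$ that vanishes on $J_1$ extends to $U_1J$. As $|U_1J:U_1|=|J:J_1|$, its corestriction to $U_1J$, and hence to $U$, is zero.

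Let $t_1$ generate $U_1$ modulo $J_1$, and let $n$ be $p$ times the order of its action on the finite group $H^1(J_1,\F_p)$. Let $U_2$ be the subgroup of index $n$ in $U_1$ that contains $J_1$. For $y\in H^1(U_2,\F_p)$, the corestriction of $y$ to $U_1$ restricts on $J_1$ to $\sum_{i=0}^{n-1}t_1^i(y|_{J_1})=0$. So corestriction from $U_2$ to $U$ is zero, and $L_p(\overline H)=0$.

\medskip
\noindent\textbf{Case 2: paths with non-trivial stabiliser have bounded length.}
There are then finitely many orbits of pairs of distinct edges $e,f$ with $G_e\cap G_f\ne1$. Since edge groups are closed, there is a normal subgroup $G_0$ of finite index for which no such pair lies in a single $G_0$-orbit.

Choose a minimal connected subgraph $\Delta$ of $X/G_0$ whose group $G_\Delta$ is not free. It has an edge. Collapse all its other edges. By minimality, this gives an efficient action of $G_\Delta$ with free vertex groups, and it is malnormal by the choice of $G_0$. Applying Lemma \ref{lem:move} repeatedly with $\E=\{1\}$, we may assume that all vertex patterns are $2$-thick.

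Now delete the edges with trivial stabiliser, which changes no weights. The group $G_\Delta$ is the free product of a free group and stabilisers of the remaining components. So one of these stabilisers, $H$, is not free. Its component has an edge, and $\overline H=\widehat H$. Proposition \ref{pro:malnormal} gives $L_p(\overline H)=0$.
\end{proof}

\section{Free factors of groups with a hierarchy}\label{sec:proof}

The main result of this section makes no assumption about hierarchies.

\begin{teo}\label{teo:comb}
Let $G$ act efficiently on a tree $X$, and let $S$ be a $\widehat G$-tree. If $S$ is resolved for every vertex group of $X$, then it is resolved for $G$.
\end{teo}

\subsection{Resolving profinite trees}
We start with virtually free groups. The argument is the derivation method of \cite{GJ}. For standard trees of free products, the result is contained in \cite[Theorem 1.3]{JSZ}.

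\begin{lem}\label{lem:vfree}
Let $G$ be finitely generated and virtually free, and let $u$ be a vertex of a $\widehat G$-tree $S$. Then $G$ has a free splitting with $S$-elliptic vertex groups in which $G_u$ is elliptic.
\end{lem}

\begin{proof}
By \eqref{eq:tree}, the map $g\mapsto gu-u$ is a derivation $G\to\F_p[[E]]$ with kernel $G_u$. By Theorem \ref{teo:known}(2), its image lies in a free $\F_p[G]$-module. By Theorem \ref{teo:known}(3), $G_u$ is a vertex group of an action with finite edge groups.

The vertex groups in the other orbits are finitely generated and virtually free. So we may refine the action until each vertex group is finite or conjugate to $G_u$. These groups are all $S$-elliptic, and Lemma \ref{lem:collapse} applies.
\end{proof}

\begin{pro}\label{pro:upgrade}
Let $G$ be finitely generated and residually finite, and let $S$ be a $\widehat G$-tree. If $G$ acts on a tree with $S$-elliptic vertex groups, then $S$ is resolved for $G$.
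\end{pro}

\begin{proof}
By Lemma \ref{lem:collapse}, there is a free splitting $T$ with $S$-elliptic vertex groups. Choose one with $\mu(T)$ minimal. It suffices to show that every $S$-elliptic element $h$ lies in $\E(T)$. Suppose that $h$ does not.

Among the free splittings $Y$ with $\E(T)\cup\{h\}\subseteq\E(Y)$, choose one in which the vertex group $A$ containing $h$ has least rank. After refining the other orbits of vertices by means of $T$, we may assume that their stabilisers are $S$-elliptic. We will show that $A$ is $S$-elliptic too. By \eqref{eq:drop}, this contradicts the choice of $T$.

The pattern $(A,\E(T)\cap A,A/\langle h\rangle)$ is $1$-thick. Otherwise an edge of weight $0$ would give a non-trivial free splitting of $A$ in which $h$ and $\E(T)\cap A$ are elliptic. By Grushko's theorem, refining $Y$ by it would lower the rank of $A$.

For $N\unlhd A$ of finite index, put $K=\langle N\cap\E(T)\rangle$. We check that $\langle h\rangle$ is closed in $A$. Let $g\in A\smallsetminus\langle h\rangle$, and let $o$ be a vertex on the axis of $h$ in $T_A$. For deep $N$, the segments $[o,h^2o]$ and $[o,go]$ embed in $T_A/K$. So $g\in h^nK$ is possible for at most two values of $n$, which do not depend on $N$. These are excluded for deep $N$. As $A/K$ is LERF, $\langle h\rangle$ is closed.

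Since $A$ is a free factor of $G$, we have $\overline A=\widehat A$, and $S/\overline K$ is a $\widehat{A/K}$-tree. By Lemma \ref{lem:vfree}, $A/K$ has a free splitting in which the image of $h$ is elliptic and whose vertex groups are elliptic in $S/\overline K$. All its edges have weight $0$, so for deep $N$ it is a point, by Proposition \ref{pro:persist}. Thus $A$ fixes a vertex of $S/\overline K$, and hence of $S/\overline N$, for deep $N$. So $A$ is $S$-elliptic.
\end{proof}

\subsection{Proof of Theorem \ref{teo:comb}}
Let $\E$ be the set of $S$-elliptic elements of $G$. We use induction on $c(X)$, and then on the number of orbits of edges, over all triples $(G,X,S)$. There is nothing to prove if $X$ is a point.

\medskip
\noindent\textbf{Case 1: the pattern at some vertex is not $2$-thick.}
Take $X_1$ from Lemma \ref{lem:move}. Its vertex groups are free factors of those of $X$, so $S$ is resolved for them by minimal subtrees. As $c(X_1)<c(X)$, induction applies.

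\medskip
\noindent\textbf{Case 2: some edge group $G_e$ is $S$-elliptic.}
Delete the orbit of $e$. By induction, $S$ is resolved for the stabiliser of each component. The incident conjugates of $G_e$ are elliptic in these resolving trees, so we may replace each component by its resolving tree. This gives an action of $G$ with $S$-elliptic vertex groups, and Proposition \ref{pro:upgrade} applies.

\medskip
\noindent\textbf{Case 3: all patterns are $2$-thick and no edge group is $S$-elliptic.}
We show that $G$ is $S$-elliptic, so that a point resolves $S$.

Let $N\unlhd G$ be deep. For each vertex or edge $x$ put $K_x=\langle N\cap\E\cap G_x\rangle$, and let $K$ be generated by all the $K_v$. Apply Lemma \ref{lem:fill} to the resolving trees of the vertex groups. It gives $K_v\cap G_e=K_e$ at both endpoints of each edge. So $G'=G/K$ acts on the tree $X'=X/K$ with stabilisers $G'_x=G_x/K_x$. By the same lemma, the vertex groups are virtually free, the edge groups are infinite, and the action of $N/K$ is clean. By Lemma \ref{lem:clean}, the action of $G'$ is efficient.

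Let $S'=S/\overline K$, which is a $\widehat{G'}$-tree. By Lemma \ref{lem:vfree} and Proposition \ref{pro:upgrade}, $S'$ is resolved for each $G'_v$. Compute $c(X')$ using the $S'$-elliptic elements, which include all torsion elements. By Lemma \ref{lem:fill}(1) and \eqref{eq:drop}, we have $c(X')\le c(X)$. The inequality is strict if some $G'_v$ contains an $S'$-elliptic element of infinite order.

We claim that $G'$ has a free splitting $Y$ with $S'$-elliptic vertex groups. If $c(X')<c(X)$, this holds by induction. Suppose that $c(X')=c(X)$. If $N/K$ were not free, Theorem \ref{teo:free} and Lemma \ref{lem:L}(1) would give an $S'$-elliptic subgroup containing an element of infinite order of some $G'_v$. That is impossible here. So $G'$ is virtually free, and the claim follows from Lemma \ref{lem:vfree}.

Let $\varepsilon$ be an edge of $Y$. The vertices and edges $x$ of $X'$ with $\varepsilon\subseteq Y_{G'_x}$ form a subgraph. It is finite, since $X'/G'$ and each $Y_{G'_x}/G'_x$ are finite and $\varepsilon$ has trivial stabiliser. If it were non-empty, it would have a vertex $v$ of valence at most $1$. Then $\varepsilon$ would have weight at most $1$ in the free splitting $Y_{G'_v}$ of $G'_v$, contrary to Proposition \ref{pro:persist}.

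Hence every $G'_v$ fixes a vertex of $Y$. The edge groups are non-trivial, so these vertices all coincide, and $Y$ is a point. Thus $G$ fixes a vertex of $S'$, and hence of $S/\overline N$. This holds for all deep $N$, so $G$ is $S$-elliptic. \qed

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{teo:tree}]
We use induction on the construction of $\HH$, whose members are all finitely presented and residually finite. The case of an efficient action is Theorem \ref{teo:comb}.

Suppose that $S$ is resolved for a subgroup $G_0$ of finite index in $G$. By \cite{Du}, $G$ acts on a tree whose vertex groups are finite or one-ended. The finite ones are $S$-elliptic. A one-ended vertex group $B$ has a normal subgroup $B_0\le G_0$ of finite index. Being one-ended, $B_0$ is elliptic in the resolving tree for $G_0$. So it fixes a unique vertex of $S$, which $B$ then fixes as well. Proposition \ref{pro:upgrade} finishes the proof.
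\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
If $G=H*L$, then $h(G,H,\gamma,P)=|\Hom(L,P)|$, so (a) implies (b). Condition (b) gives the same independence for continuous homomorphisms $\overline H\to P$ and their extensions to $\widehat G$. By \cite[Proposition 3.1]{GJ}, this is equivalent to (c).

Let $\widehat G=\Gamma_1\amalg\Gamma_2$, let $S$ be the standard tree, and let $T$ resolve $S$. The group $G\cap\Gamma_1$ is the stabiliser in $G$ of a vertex of $S$. If it is non-trivial, it is a maximal $S$-elliptic subgroup, and hence a vertex stabiliser of $T$. In either case it is a free factor of $G$. If $\Gamma_1=\overline H$, then $G\cap\Gamma_1=H$ because $H$ is closed. So (c) implies (a).

If both $\Gamma_i$ are non-trivial, then $G$ is not $S$-elliptic, so $T$ is not a point. Also $\widehat G$ is not abelian, so $G\not\cong\Z$. Hence $G$ is a non-trivial free product. The converse is clear.
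\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:grushko}]
Identify $\widehat G$ with $\widehat B$, and let $S$ be the standard tree of $\widehat{G_1}\amalg\dots\amalg\widehat{G_s}\amalg\widehat{F_r}$. Each $B_j$ is elliptic in every free splitting of $B$, so it is $S$-elliptic by Theorem \ref{teo:tree}. Thus each $\widehat{B_j}$ lies in a conjugate of some $\widehat{G_i}$, and the same holds with the roles exchanged.

In each decomposition, distinct conjugates of the factors intersect trivially. Hence the two families agree up to conjugacy. Factoring out the closed normal subgroup that they generate gives $\widehat{F_r}\cong\widehat{F_q}$, so $r=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:cd}]
We again use induction on the construction of $\HH$. The first assertion clearly passes to finite extensions. Let $G$ act efficiently with vertex groups in $\HH$. If some $G_v$ is not virtually free, we are done by induction, since $\widehat{G_v}\le\widehat G$.

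Otherwise $G\cap U$ contains a subgroup of finite index whose vertex groups are free, and this subgroup is not free. Let $H$ be the subgroup of it given by Theorem \ref{teo:free}. Since $H$ contains a non-trivial element of a free vertex group, $\overline H$ contains $\widehat\Z$. Lemma \ref{lem:L}(2) gives $\cd_pU\ge\cd_p\overline H\ge2$.

It follows that $H^2(U_0,\F_p)\ne0$ for some open subgroup $U_0$ of $\widehat G$. This group embeds in $H^2(G\cap U_0,\F_p)$ by \cite[I.2.6]{Se}.
\end{proof}

\end{document}
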